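\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\sigma}

\title[Bombieri--Lang for generic hypersurfaces]{Jet differentials and the Bombieri--Lang conjecture for generic hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bombieri--Lang conjecture, the arithmetic form of the Green--Griffiths--Lang conjecture, is false over global fields of positive characteristic, already for smooth hypersurfaces. We prove that it nevertheless holds, in its strong form over finite separable extensions, for almost all hypersurfaces of general type. More precisely, for all but finitely many pairs $(N,d)$ with $d\ge N+2$ and over every global function field, almost every hypersurface of degree $d$ in $\PP^N$ has only finitely many points over each such extension outside a fixed closed subset of dimension at most $2N-2-d$. This subset is empty for $d\ge 2N-2$, which is optimal.
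\end{abstract}

\maketitle

\section{Introduction}

The conjecture of Green--Griffiths \cite{gg} and Lang \cite{lang} predicts that the entire curves on a variety of general type lie in a proper closed subset. Its arithmetic counterpart, the strong Bombieri--Lang conjecture \cite{lang}, predicts that outside such a subset there are finitely many rational points over each finite extension of the ground field. A smooth hypersurface of degree $d$ in $\PP^N$ is of general type exactly when $d\ge N+2$.

For entire curves on generic hypersurfaces, Siu \cite{siu} proposed to construct a jet differential and then to differentiate it along the universal family. This was made effective in \cite{dmr}. B\'erczi \cite{b} obtained a polynomial degree bound conditional on a positivity conjecture for Thom polynomials, and B\'erczi and Kirwan \cite{bk} proved one unconditionally. By a different method, Guo, Hou and Xie \cite{ghx} recently showed that for large $N$ almost every complex hypersurface of degree $d\ge 2N-2$ is hyperbolic. On the arithmetic side, Mourougane \cite{mour} used jet differentials to treat general hypersurfaces of high degree over complex function fields, and a proof of the conjectures of Vojta and Bombieri--Lang has been announced in \cite{oai}.

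No theorem covering all varieties of general type can hold in characteristic $p$. Fermat surfaces of arbitrarily large degree can be unirational \cite{shioda}, and there are non-isotrivial counterexamples as well \cite{gas}. The known positive results concern special classes, such as curves \cite{samuel}, subvarieties of semiabelian varieties \cite{hr} and varieties with ample cotangent bundle \cite{gr}. In this paper we show that generic hypersurfaces satisfy the conjecture in every characteristic, throughout the range of general type apart from finitely many pairs $(N,d)$.

Let $\FF$ be an algebraically closed field and $K$ the function field of a curve over $\FF$. Fix a separating element $t\in K$. The Hasse derivatives $D_j$ with respect to $t$ extend to every finite separable extension $L$ of $K$. For a form $F$ with coefficients in $K$, put $j_kF=(F,D_1F,\dots,D_kF)$, and let $h(F)$ be the degree of the smallest effective divisor bounding the poles of its coefficients. A point $x\in\PP^N(L)$ is a morphism from the smooth projective curve with function field $L$. We write $\deg_Lx$ for the degree of $x^*\cO(1)$ and $g(L)$ for the genus.

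\begin{theorem}\label{height}
There is an absolute constant $N_0$ with the following property. Let $N\ge2$ and $d\ge N+2$, and assume that $N\ge N_0$ or $d\ge N+10^5$. Then there are an integer $k$, a nonzero polynomial $\Delta$ over $\FF$ and a constant $c$ such that the following holds for every form $F$ of degree $d$ in $N+1$ variables over $K$ with $\Delta(j_kF)\ne0$. The hypersurface $X_F\subset\PP^N$ is smooth, and it has a closed subset $Z$ of dimension at most $2N-2-d$, empty if $d\ge 2N-2$, such that
\[
\deg_Lx\le c\,\bigl(g(L)+[L:K](h(F)+1)\bigr)
\]
for all finite separable $L/K$ and all $x\in(X_F\setminus Z)(L)$.
\end{theorem}

Over a finite constant field this gives the main result.

\begin{theorem}[Bombieri--Lang for almost all hypersurfaces]\label{main}
Let $(N,d)$ be as in Theorem \ref{height}, and let $K_0$ be a global function field with a place $\infty$. Choose $F$ uniformly among the forms of degree $d$ with coefficients in $H^0(\cO(n\infty))$. With probability tending to $1$ as $n\to\infty$:
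\begin{enumerate}
\item there is a closed $Z\subsetneq X_F$, empty or of dimension at most $2N-2-d$, such that $(X_F\setminus Z)(L)$ is finite for every finite separable $L/K_0$;
\item $X_F(L)$ is finite for every such $L$ if and only if $d\ge 2N-2$.
\end{enumerate}
\end{theorem}

We have not computed $N_0$. The finitely many remaining pairs $(N,d)$ and points over inseparable extensions are not covered.

The proof has two parts. In Sections \ref{sec:jets} and \ref{sec:slopes} we use one jet differential of very high order to show that, for a point $x$ of large height, some of the forms vanishing at $x$ are unexpectedly large. The existence of this differential rests on Demailly's averaging phenomenon \cite{dem}, which Cadorel \cite{cad} established in arbitrary characteristic. We need a relative version with control of the leading term, and prove it directly. The differentiation is a weighted form of Siu's method, and the bundles of forms vanishing at a point are those used by Clemens, Ein and Voisin, see \cite{voisin}.

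In Sections \ref{sec:ideal} and \ref{sec:proof} we study the ideal of \emph{small} forms vanishing at $x$, and show that it cuts out a curve of low degree which passes through $x$ and lies in $X_F$. Here we combine heights of Chow forms, as in transcendence theory, with the theorems of Macaulay, Green and Gotzmann, as in Green's work on Noether--Lefschetz loci. A related comparison, for heights of spaces of functionals containing the evaluation at a point, is central to \cite{ghx}. Nothing from \cite{oai} is used.

\section{Jet differentials}\label{sec:jets}

\subsection{Jets of a family}

For a scheme $\cY$ of finite type over $\FF$, the jet scheme $J_k\cY$ represents the functor $R\mapsto\cY(R[z]/z^{k+1})$. The Taylor homomorphism $f\mapsto\sum D_j(f)z^j$ gives a map $j_k:\cY(L)\to J_k\cY(L)$. More generally, let $\Psi:\operatorname{Spf}L[[c_1,\dots,c_n]]\to\cY$ be a formal map. Applying the Taylor homomorphism to its coefficients and substituting $\sum_jc_i^{(j)}z^j$ for $c_i$, we get a formal map $j_k\Psi$ to $J_k\cY$. This operation commutes with substitution of power series without constant term.

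Let $W$ be a smooth projective variety over $\FF$ with a very ample line bundle $A$, and let $S$ be an affine space. By a \emph{family} we mean a closed subscheme $\cY\subset W\times S$ whose generic fibre over $S$ is smooth and geometrically irreducible of dimension $r\ge1$, with canonical bundle induced by a line bundle $\cK$ on $W$. Let $F\in S(L)$, and let $y$ be a smooth $L$-point of the fibre $Y_F$. Formal coordinates $y_1,\dots,y_r$ at $y$ define a formal map $\iota$ to $\cY$. Through $j_k\iota$, the $y_i^{(j)}$ are formal coordinates at $j_ky$ on the fibre of $J_k\cY\to J_kS$ over $j_kF$.

\subsection{A jet differential with balanced leading term}

\begin{proposition}\label{jets}
For every family there is a constant $C$ with the following property. For $0<\eps<1$ there are positive integers $k,\mu$, a nonzero polynomial $\Delta$ on $J_kS$ and a section $P$ of $\cL=\cK^{-\mu}\otimes A^{\lfloor\eps\mu\rfloor}$ over $J_k\cY$ such that, whenever $\Delta(j_kF)\ne0$, the fibre $Y_F$ is smooth and the following holds for all $y$ and all formal coordinates at $y$. The series $P\circ j_k\iota$ contains a monomial of degree at most $C\eps\mu$ in $y_1^{(0)},\dots,y_r^{(0)}$, and of degree at most $(1+\eps)\mu$ in $y_i^{(1)},\dots,y_i^{(k)}$ for each $i$.
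\end{proposition}

\begin{proof}
Let $Y$ be the generic fibre of $\cY\to S$, extended to the function field of $J_kS$, and let $\Omega=\Omega_Y$. The generic fibre of $J_k\cY\to J_kS$ is, locally over $Y$, an affine space with coordinates $y_i^{(j)}$, $1\le j\le k$, to which we give weight $j$. A change of coordinates multiplies $y^{(j)}$ by the Jacobian matrix and adds a polynomial of weight at most $j$ in variables of lower order. The same rule holds for formal coordinates with coefficients in $L$. Hence the polynomials of weight at most $m$ form a vector bundle $\cE$ on $Y$, filtered lexicographically in $(m_k,\dots,m_1)$ with quotients
\[
\operatorname{Sym}^{m_1}\Omega\otimes\dots\otimes\operatorname{Sym}^{m_k}\Omega,\qquad \textstyle\sum jm_j\le m.
\]
The corresponding $\mathrm{GL}_r$-modules have filtrations by the induced (Schur) modules $S^\lambda$, whose characters are the same as in characteristic $0$ \cite[II.4.21, II.5.11]{jantzen}. We refine the filtration of $\cE$ accordingly. Put
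\[
H_k=\sum_{j\le k}\frac1j,\qquad \mu=\Bigl\lfloor\frac{mH_k}{rk+1}\Bigr\rfloor,\qquad a=\lfloor\eps\mu\rfloor,\qquad \nu=\lambda-(\mu,\dots,\mu).
\]
The quotients of $\cE\otimes\cL$ are then the bundles $\cG_\nu=S^\nu\Omega\otimes A^a$. Let $\rho_\nu$ denote their ranks.

\emph{Cohomology of the quotients.} There is an integer $C_0\ge1$, depending only on the family, such that for all dominant $\nu$, with $a_\nu=C_0\lceil|\nu|+1\rceil$:
\begin{enumerate}[(a)]
\item $S^\nu\Omega\otimes A^n$ has no higher cohomology for $n\ge a_\nu$;
\item there are injections $(A^{-a_\nu})^{\oplus\rho_\nu}\to S^\nu\Omega\to(A^{a_\nu})^{\oplus\rho_\nu}$.
\end{enumerate}
For (a), twist the line bundles on the flag bundle of $\Omega$ attached to generators of the semigroup of dominant weights by a power of $A$, so that they become globally generated. The total space of the sum of their inverses is proper over the product of $Y$ with an affine space, and $A$ is ample on this product. Serre vanishing for the direct image of the structure sheaf treats all $\nu$ at once. For (b), choose a rational frame of $\Omega$, and note that the matrix coefficients of $S^\nu$ have degree $O(|\nu|)$ in the entries of a matrix and of its inverse.

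Call $\nu$ \emph{balanced} if $|\nu|\le\eps\mu/4C_0$. For balanced $\nu$ and large $m$, (a) and (b) give
\[
h^1(\cG_\nu)=0,\qquad h^0(\cG_\nu)\ge\rho_\nu(\eps\mu/3)^r/r!.
\]
For any $\nu$, the Koszul complex of $r+1$ sections of $A^{a_\nu}$ without common zero gives an acyclic resolution of $\cG_\nu$. With (b), this shows that $h^1(\cG_\nu)\le C_1\rho_\nu(\mu+|\nu|)^r$.

\emph{Most quotients are balanced.} Choose a monomial $\prod(y_i^{(j)})^{m_{ij}}$ of weight at most $m$ at random. As $m\to\infty$, the vector $(jm_{ij}/m)$ becomes uniform on the standard simplex of dimension $rk$. Its coordinates have mean $1/(rk+1)$, have $n$-th moments at most $n!/(rk+1)^n$, and are negatively correlated. So in the limit each $\mu^{-1}\sum_jm_{ij}$ has mean $1$, variance at most $2/H_k^2$, and all moments bounded independently of $k$.

Now choose a quotient with probability proportional to its rank. Taking the trace of the Casimir operator shows that the mean square norm of the weights of $S^\nu$ is at least $|\nu|^2/(r+1)$. Thus the mean of $|\nu|^2/\mu^2$ is $O(H_k^{-2})$. The higher moments of $|\nu|/\mu$ are bounded, since $|\lambda|\le\sum m_{ij}$. By the Cauchy--Schwarz inequality, for $m\gg k\gg0$,
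\[
\sum_{\text{balanced}}h^0(\cG_\nu)>\sum_{\text{all}}h^1(\cG_\nu),
\qquad\text{hence}\qquad
h^0(\cE\otimes\cL)>\sum_{\text{unbalanced}}h^0(\cG_\nu).
\]
Consequently some section $P$ of $\cE\otimes\cL$ has its leading term $\bar P$ in a balanced quotient.

\emph{Conclusion.} By (b), $\bar P$ vanishes to order at most $C\eps\mu$ at every geometric point of $Y$. Clear denominators in $P$. By semicontinuity and properness, the bound persists on all fibres over a dense open set $\{\Delta\ne0\}$. In the frame $dy_1,\dots,dy_r$, some Taylor coefficient of $\bar P$ of order at most $C\eps\mu$ therefore has a nonzero component of some torus weight of $S^\lambda$. Every entry of such a weight is at most $\lambda_1\le(1+\eps)\mu$. This gives the required monomial.
\end{proof}

\section{Slopes along points of large height}\label{sec:slopes}

From now on $S_m$ is the space of forms of degree $m$ in $N+1$ variables, $S=\bigoplus S_m$, and $\kappa=d-N-1\ge1$. All families have base $S_d$. The polynomial $\Delta$ will be the product of the discriminant and finitely many polynomials, depending only on $N$, $d$ and $\FF$, which are introduced in Propositions \ref{flag} and \ref{tangent} and Lemma \ref{count}.

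\subsection{Passing to the limit}\label{limit}

Consider a sequence of triples $(L,F,x)$ with $\Delta(j_kF)\ne0$ and $x\in X_F(L)$. Put $e=\deg_Lx$ and $e'=g(L)+[L:K](h(F)+1)$, and suppose that $e'/e\to0$. We suppress the index of the sequence. Let $C$ be the curve with function field $L$, choose a point $o\in C$, and let $D$ be the polar divisor of $F$ on $C$.

Fix a nonprincipal ultrafilter, and let $\LL$ be the ultraproduct of the fields $L$. Elements of the ultrapower of $\FF$ are called \emph{constants}. General linear forms and subspaces are always chosen to be constant. A \emph{bundle} is a sequence of vector bundles of fixed rank on the curves $C$, and its \emph{degree} is the limit of the degrees divided by $e$. Thus $x^*\cO(1)$ has degree $1$, and divisors of degree $O(e')$ can be ignored.

Let $\cE$ be a vector bundle of rank $\rho$ on $C$, and let $n_i$ be the least $n$ for which $H^0(\cE(no))$ spans a subsheaf of rank at least $i$. Then $h^0(\cE(no))\le\sum(n-n_i+1)^+$, so by Riemann--Roch $\cE$ contains $\bigoplus\cO(-n_io)$ with colength at most $\rho\,g(L)$. In the limit we may therefore treat every bundle as a direct sum of line bundles. Their degrees are its \emph{slopes}, and they are finite for all bundles used below. In particular, in any characteristic:
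\begin{enumerate}[(S1)]
\item a subsheaf of rank $\rho$ has degree at most the sum of the $\rho$ largest slopes;
\item a map from a bundle with slopes $>u$ to a bundle with slopes $\le u$ is zero.
\end{enumerate}
Both statements persist over finite extensions of $\LL$, with normalised degrees.

The \emph{height} $h(U)$ of a subspace $U\subset\overline\LL{}^n$ is minus the degree of the subbundle of $\cO^n$ that it spans. The height of a point or a polynomial is that of the line it spans, and the height of a projective variety is that of its Chow form. In this sense $x$ has height $1$ and $F$ has height $0$. We use the following standard facts. A subspace and its annihilator have the same height, and $h(U+U')\le h(U)+h(U')$. Heights of polynomials add under multiplication (Gauss's lemma), and do not increase when variables are specialised to constants. In particular, the points in which a general linear space of complementary dimension meets a variety $\Sigma$ have total height at most $h(\Sigma)$. Finally, if an integral curve $R$ passes through $x$ and is not contained in $X_F$, then B\'ezout's theorem gives
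\begin{equation}\label{bezout}
1=h(x)\le d\,h(R).
\end{equation}

Let $M_m$ be the kernel of the evaluation $\ev:S_m\otimes\cO\to x^*\cO(m)$. It has degree $-m$. We denote the slopes of $M_1$ by $-a_i$ and those of $M_d$ by $-\theta_i$, where
\[
a_1\ge\dots\ge a_N\ge0,\qquad\sum a_i=1,\qquad\theta_1\ge\theta_2\ge\dots\ge0.
\]
As $M_1\otimes S_{m-1}\to M_m$ is surjective, the slopes of every $M_m$ are at least $-a_1$. The last $N-s$ summands of $M_1$ cut out a linear space $\Lambda_s\ni x$ of dimension $s$ and height
\[
h_s=a_{s+1}+\dots+a_N.
\]
By (S1), every linear space of dimension $s$ through $x$ has height at least $h_s$.

\subsection{Weighted differentiation}

Let $\cY\subset W\times S_d$ be a family and $y\in Y_F(L)$. A \emph{spray} at $y$ is a formal map $\Psi:\operatorname{Spf}L[[c_1,\dots,c_n]]\to\cY$ with $\Psi(0)=y$, together with positive integers $n_i$, subject to the following condition. At each point of $C$, in an affine chart of $W$ containing its image, the coefficient of $c^\alpha$ in each coordinate of $\Psi$ has poles bounded by $(\sum\alpha_in_i)o+D$. We give $c_i$ the weight $n_i$, or $\lim n_i/e$ after passing to the limit.

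\begin{proposition}\label{spray}
For every family there is a nonzero polynomial $\Delta$ with the following property. Assume that $\Delta(j_kF)\ne0$ and $\deg y^*A\le2$. Let $\Psi$ be a spray at $y$ with limit weights at most $1$, through which the formal neighbourhood of $y$ in $Y_F$ factors, so that the $c_i$ become formal functions on $Y_F$ vanishing at $y$. Suppose that $r$ of them are formal coordinates, and that the expansion of each $c_i$ in these coordinates involves only monomials of weight at least $n_i$. If $w$ is the sum of the limit weights of the $r$ coordinates, then
\[
\deg y^*\cK\le w+1/N.
\]
\end{proposition}

\begin{proof}
Take $P$ and $\Delta$ from Proposition \ref{jets}, and give $c_i^{(j)}$ the weight $n_i$. The series $P\circ j_k\iota$ is obtained from $P\circ j_k\Psi$ by a substitution that does not lower weights. Hence the lowest weight $n$ occurring in $P\circ j_k\Psi$ satisfies
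\[
\lim n/e\le(1+\eps)\mu w+C\eps\mu.
\]
A coefficient of lowest weight is a nonzero rational section of $y^*\cL$, because changing the trivialisation of $\cL$ multiplies the series by a unit.

Let $\mathfrak d$ be the different of $t:C\to\PP^1$, which has degree $O(e')$. Inverting the Taylor series of $t$ in a local parameter shows that $D_j$ maps $\cO(E)$ into $\cO(E+j(2\mathfrak d+E_{\mathrm{red}}))$ for every effective divisor $E$. On each of finitely many charts of $W$, the section $P$ is a fixed polynomial in the jet coordinates. So the poles of our coefficient are bounded by $no$ plus a fixed multiple of $\mathfrak d+D+o$. It follows that
\[
\lim n/e\ge-\deg y^*\cL\ge\mu(\deg y^*\cK-2\eps).
\]
Since $w\le r$, it suffices to take $\eps$ small.
\end{proof}

\subsection{Two inequalities}

\begin{proposition}\label{flag}
Let $0\le s<N$ and $0<\s\le1$, and put $r_s=(s+1)(N-s)+s$. Then
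\begin{equation}\label{R}
\kappa-s+N(1-h_s)\le r_s\s+\sum_{\theta_i\ge\s}\min\bigl(\theta_i,\,2(\theta_i-\s)\bigr)+\frac1N.
\end{equation}
\end{proposition}

\begin{proof}
Let $W_s$ be the variety of pairs consisting of an $s$-plane and a point on it, and let $v=(x,\Lambda_s)\in W_s(L)$. Then $\dim W_s=r_s$, and the tautological sequences give $\deg v^*T_{W_s}=s+1+Nh_s$.

Let $E_i$ be the basis of $M_d$ from Section \ref{limit}, so that $E_i$ has height $\theta_i$ and its only pole is at $o$. Let $\rho$ be the number of $i$ with $\theta_i\ge2\s$. Choose forms $G_0,\dots,G_\rho$ over $\FF$ spanning a complement of $\langle E_i:i>\rho\rangle$ in $S_d\otimes L$. Consider the family of hypersurfaces in $W_s\times\PP^{\rho+1}$ given on an affine chart of the second factor by
\[
F+\lambda_0G_0+\dots+\lambda_\rho G_\rho=0.
\]
Its generic member is smooth and geometrically irreducible if $(G_0,\dots,G_\rho)$ lies in a certain dense open set. By quasi-compactness of the Grassmannian, finitely many tuples from this set provide complements to all subspaces. So only finitely many families occur. At $y=(v,0)$ the Pl\"ucker--Segre bundle has degree at most $2$, and by adjunction $\deg y^*\cK=d-s-1-Nh_s$. This is the left side of \eqref{R}.

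For $\xi\in\gl_{N+1}$ put $\gamma=1+\xi$, and define
\[
\Psi(\xi,\lambda,c)=\Bigl(\gamma v,\ \lambda,\ \gamma\cdot\bigl(F+\textstyle\sum c_iE_i\bigr)-\sum\lambda_jG_j\Bigr).
\]
This is a spray if $c_i$ has weight $\max(\theta_i,\s)$ and the entries of $\xi$ and $\lambda$ have weight $\s$. To factor the germ of $Y_F$ through it, restrict $\xi$ to a subspace mapping isomorphically to $T_vW_s$, and solve
\[
\textstyle\sum c_iE_i=\gamma^{-1}\cdot\bigl(F+\sum\lambda_jG_j\bigr)-F.
\]
By the choice of the $G_j$, the differentials of $c_1,\dots,c_\rho$ on $Y_F$ are independent, already along $\xi=0$.

Go through the variables of the spray by decreasing weight, keeping each one whose differential is independent of those kept before. This gives $r=r_s+\rho$ coordinates, including $c_1,\dots,c_\rho$. A discarded variable has weight less than $2\s$. It is a linear combination of coordinates of at least its own weight, plus terms of order at least two, which have weight at least $2\s$. So Proposition \ref{spray} applies, with
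\[
w\le(r_s+\rho)\s+\sum(\theta_i-\s)^+.
\]
An index with $\theta_i\ge2\s$ contributes $\theta_i$ to this bound, and one with $\s\le\theta_i<2\s$ contributes $\theta_i-\s$.
\end{proof}

For the second inequality, consider the universal hypersurface in the product of $\PP^N$ with the total space of $S_d\otimes\cO(D)$. It is smooth over $C$. Let $T$ be its relative tangent bundle along the section $(x,F)$. This is an extension of $x^*T_{\PP^N}$ by $M_d(D)$, and it contains $T_xX_F$. Let $\tau$ be the largest slope of $T^*$. For $\s>0$, let $\Theta(\s)\subset T^*$ be the sum of the summands of slope at least $\s$, and let $r(\s)$ be the rank of $\Theta(\s)\to T_x^*X_F$.

\begin{proposition}\label{tangent}
If $\tau<2\s\le1$, then $\kappa\le N\s+r(\s)(\tau-\s)+1/N$.
\end{proposition}

\begin{proof}
Take the inclusion $\bigoplus\cO(-n_io)\subset T$ from Section \ref{limit}, and replace each $n_i$ by $\max(n_i,\lceil\s e\rceil)$. This gives a map from the first-order neighbourhood of the zero section of $\bigoplus\cO(-n_io)$ to the universal hypersurface. The obstructions to extending it to higher order lie in the groups
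\[
H^1\bigl(C,T(\textstyle\sum\alpha_in_i\,o)\bigr),\qquad|\alpha|\ge2,
\]
which vanish because $2\s>\tau$. We obtain a spray which is a formal isomorphism over $L$. Select $N-1$ coordinates on $X_F$ as in the previous proof. At most $r(\s)$ of them have weight greater than $\s$, and these have weight at most $\tau$. Now apply Proposition \ref{spray}.
\end{proof}

\section{The ideal of small forms}\label{sec:ideal}

For $\s>0$, let $I_m(\s)$ be the sum of the summands of $M_m$ of slope greater than $-\s$. Equivalently, it is spanned by the forms of height less than $\s$ vanishing at $x$. So $I=\bigoplus I_m(\s)$ is an ideal, and the bundles $\cA_m(\s)=S_m/I_m(\s)$ form a graded algebra. They are globally generated, so their slopes are nonnegative, and no subsheaf has larger degree than the whole bundle. Put
\[
q_m(\s)=h(I_m(\s))=\deg\cA_m(\s),\qquad p_m(\s)=m-q_m(\s),\qquad H(m)=\operatorname{rk}\cA_m(\s).
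\]
Then $-p_m(\s)$ is the sum of the slopes of $M_m$ that are at most $-\s$. In particular
\[
H(m)\le1+p_m(\s)/\s,\qquad p_d(\s)=\sum_{\theta_i\ge\s}\theta_i.
\]
If exactly $s$ of the $a_i$ are at least $\s$, then $H(1)=s+1$ and $q_1(\s)=h_s$.

\subsection{Multiplication by a positive line bundle}

Let $\delta_m(\s)$ be the infimum of $m-\deg\cG$ over the line subsheaves $\cG\subset\cA_m(\s)$ on which $\ev$ is nonzero. Clearly $p_m(\s)\le\delta_m(\s)\le m$.

\begin{lemma}\label{kill}
\begin{enumerate}
\item Let $\s'>\s$. If $\cA_m(\s)$ has a line subsheaf of degree at least $\s'-\s$, then $\delta_{m+n}(\s)\le m+\delta_n(\s')$ for all $n\ge0$.
\item If a positive integer $j$ satisfies $j\,q_1(\s)>(a_1-\s)H(1)$, then $\delta_m(\s)\le j$ for all $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\cG$ be the line subsheaf. The kernel of $\ev$ in any $\cA_i(\s)$ has slopes at most $-\s$. So $\ev$ is nonzero on $\cG$. Moreover $\cG\otimes(I_n(\s')/I_n(\s))$ has slopes greater than $-\s$, so by (S2) it maps to zero in $\cA_{m+n}(\s)$. Multiplication therefore induces a map $\cG\otimes\cA_n(\s')\to\cA_{m+n}(\s)$ compatible with $\ev$.

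(2) If $\s>a_1$, then $\cA_m(\s)=x^*\cO(m)$ and $\delta_m(\s)=0$. Otherwise $\cA_1(\s)$ has a summand of degree $u\ge q_1(\s)/H(1)>0$. Since $\ev$ is nonzero on it, its $j$-th power is a line subsheaf of $\cA_j(\s)$. Apply (1) with $\s'=\s+ju>a_1$.
\end{proof}

\begin{lemma}\label{vertical}
We have $r(\s)+\deg\Theta(\s)\le\delta_d(\s)$. If $r(\s)=0$, then $\Theta(\s)=0$. In particular, $\delta_d(\s)\le1$ implies $\tau<\s$.
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(\s)$. By (S2), $\Theta$ annihilates the image of $\gl_{N+1}\otimes\cO\to T$, $\xi\mapsto(\xi x,\xi F)$. This image and $M_d$ span $T$, so $\Theta$ embeds in $M_d^*$. Let $\tilde\Theta\subset S_d^*$ consist of the functionals whose restriction to $M_d$ lies in $\Theta$. It contains $\ev$, annihilates $I_d(\s)$ by (S2), and has degree at least $\deg\Theta-d$.

For $\varphi\in\tilde\Theta$ the functional $\xi\mapsto\varphi(\xi F)$ vanishes on the stabiliser of $x$. It thus defines an element $\beta(\varphi)$ of $x^*\Omega_{\PP^N}=M_1\otimes x^*\cO(-1)$, a bundle with slopes at most $-1$. We have $\beta(\ev)=-dF(x)$, and on $T_xX_F$ the covector $-\beta(\varphi)$ agrees with the element of $\Theta$ given by $\varphi$. So $\beta$ has rank $r(\s)+1$.

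Let $\cG\subset\cA_d(\s)$ be a line subsheaf on which $\ev$ is nonzero, and let $\Theta'\subset\tilde\Theta$ be its annihilator, a hyperplane. Then $\deg\Theta'\ge\deg\Theta-d+\deg\cG$. On the other hand, $\beta|_{\Theta'}$ has rank at least $r(\s)$, and its kernel lies in a trivial bundle. Hence $\deg\Theta'\le-r(\s)$, which proves the first assertion.

By the Nullstellensatz, a power of the discriminant times a power of each variable lies in the ideal generated by the universal form and its partial derivatives. So $dF(x)$ has only $O(e')$ zeros, and spans a subbundle of degree $-d$. If $r(\s)=0$, this subbundle contains the image of $\beta$. Then $\deg\tilde\Theta\le-d$, so $\deg\Theta\le0$ and $\Theta=0$.
\end{proof}

\subsection{Hyperplane sections}

We now fix $\s$ and drop it from the notation. Let $b(m)=\dim(S/(I,l))_m$ for a general linear form $l$.

Recall the following theorems, valid over any infinite field \cite[4.2.10, 4.2.12, 4.3.3]{bh}. Let $J\subset S_m$ have codimension $H=\sum_{i\le m}\binom{c_i}{i}$, where $c_m>c_{m-1}>\cdots$. Green's theorem says that for general $l$ the codimension of $J+lS_{m-1}$ is at most $\sum\binom{c_i-1}{i}$. If $H\le m$, then $S_1J$ has codimension at most $H$ (Macaulay), and in case of equality $J$ defines a finite scheme of length $H$ (Gotzmann). Green's bound has three consequences which we shall use:
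\begin{enumerate}[(G1)]
\item if $H\le m$, then $J+lS_{m-1}=S_m$;
\item if $H<\binom{m+2}2$, then $J+lS_{m-1}$ has codimension at most $2H/(m+3)$;
\item if $H\le Cm^2$ with $C\ge1$ and $m$ large in terms of $C$, then $J+(l_0,l_1)S_{m-1}$ has codimension at most $3C$ for general $l_0,l_1$.
\end{enumerate}
In (G2) the bound counts the $i$ with $c_i=i+1$. In (G3), applied twice, it counts those with $c_i=i+2$.

\begin{lemma}\label{colon}
Let $l$ be a linear form over $\overline\LL$ with $l(x)\ne0$, and let $U=\{G\in S_m:lG\in I_{m+1}\}$. Then
\[
q_m+\s\dim(U/I_m)\le h(U)\le q_{m+1}+H(m)h(l).
\]
Consequently $q_m$ is nondecreasing in $m$, and
\begin{equation}\label{sum}
\sum_{i=0}^m\dim(S/(I,l))_i\le\Bigl(1+\frac m\s\Bigr)\Bigl(1+\frac m\s\,h(l)\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
We have $I_m\subset U\subset M_m$, and $M_m/I_m$ has slopes at most $-\s$. This gives the lower bound. Multiplication by $l$ embeds $S_m/U$, twisted by a line bundle of degree $-h(l)$, in $\cA_{m+1}$. This gives the upper bound. The left side of \eqref{sum} is $H(m)$ plus the sum of the dimensions of $U/I_i$ over $i<m$. Sum the inequalities, and use $H(m)\le1+p_m/\s$ and $p_m+q_m=m$.
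\end{proof}

\begin{lemma}\label{chow}
Suppose that $(I,l_0,\dots,l_n)$ contains all forms of degree greater than $m_0$, for some linear forms $l_i$. If $\Sigma$ is an integral variety of dimension $n$ in the zero set $V(I_m)$, and $(n+1)j\le m-m_0$, then $j^{n+1}h(\Sigma)\le q_m$.
\end{lemma}

\begin{proof}
Take indeterminate linear forms $u_{i1},\dots,u_{ij}$ for $0\le i\le n$. Multiplication by the $n+1$ products $u_{i1}\cdots u_{ij}$ defines a map $S_{m-j}^{\oplus(n+1)}\to\cA_m$. It is surjective when every $u_{i\alpha}$ equals $l_i$. So it has a nonzero maximal minor. This is a polynomial in the $u_{i\alpha}$ whose coefficients are global sections of $\det\cA_m$, and hence it has height at most $q_m$. The minor vanishes whenever some $u_{0\alpha_0},\dots,u_{n\alpha_n}$ have a common zero on $\Sigma$. It is therefore divisible by $j^{n+1}$ distinct copies of the Chow form of $\Sigma$, and Gauss's lemma concludes the proof.
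\end{proof}

\subsection{A curve through the point}

\begin{proposition}\label{curve}
Let $1000\le m_1\le d$, and assume that
\begin{enumerate}[(a)]
\item for general $l_0,l_1$, the ideal $(I,l_0,l_1)$ contains all forms of degree greater than $m_1/4$;
\item $b(\lceil m_1/2\rceil)-b(m_1)\le m_1/10$;
\item $q_{m_1}\le m_1^2/(100d)$.
\end{enumerate}
Then $x$ lies on an integral curve $R\subset X_F$ over $\overline\LL$ with $\deg R\le b(\lceil m_1/2\rceil)$ and $h(R)<1/d$.
\end{proposition}

\begin{proof}
By (a), $b(m)$ is nonincreasing for $m\ge m_1/4$. Among the integers $m$ with $m_1/2\le m<m_1$, at most $m_1/10$ have $b(m)\ne b(m+1)$, and at most $m_1/50$ have $q_{m+1}-q_{m-1}\ge1$. Fix an $m$ with neither property, and put $b=b(m)$. For general $l_0,l_1$ the element $\zeta=l_1(x)/l_0(x)$ has height $1$.

We claim that for $j=m,m+1$ the map
\[
l_1-zl_0:S_{j-1}\to\cA_j
\]
has its generic rank $\rho$ at $z=\zeta$. Its $\rho$-th exterior power is a global section of $\bigwedge^\rho S_{j-1}^*\otimes\bigwedge^\rho\cA_j$, depending polynomially on $z$. Factor it over $\LL$ as $f(z)\,\alpha(z)\otimes\beta(z)$, where $f$ is a scalar polynomial and the polynomial vectors $\alpha,\beta$ have no zeros. Gauss's lemma gives
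\[
0\le-h(f)-h(\alpha)+\deg\beta,
\]
where $\deg\beta$ is the degree of the line subbundle spanned by the vector of coefficients of $\beta$. The slopes of $\bigwedge^\rho\cA_j$ are at most $q_j$, so $\deg\beta\le q_j$. At a general constant $z$, the vector $\alpha(z)$ is the Pl\"ucker vector of the annihilator of the kernel. Lemma \ref{colon} then gives $h(\alpha)\ge q_{j-1}$. Thus $h(f)<1$, so $f(\zeta)\ne0$, as claimed.

Let $\mathfrak o$ be the localisation of $\LL[z]$ at $z=\zeta$, and put $\cB=(S\otimes\mathfrak o)/(I,l_1-zl_0)$. By the claim, $\cB_m$ and $\cB_{m+1}$ are free of rank $b$. By (a), multiplication by $l_0$ maps $\cB_{m-1}$ onto $\cB_m$, and $\cB_m$ isomorphically onto $\cB_{m+1}$. For each linear form $l$ we get an operator $l/l_0$ on $\cB_m$, which sends $l_0G$ to $lG$ for $G\in\cB_{m-1}$. These operators commute, and a form $G$ of degree $m$, evaluated on them, sends $l_0^m$ to $G$.

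So $\cB_m$ is a quotient algebra of the coordinate ring over $\mathfrak o$ of the chart $l_0\ne0$. Its spectrum is finite and flat of degree $b$ over $\mathfrak o$, and lies in $V(I_m,l_1-zl_0)$. It contains $(x,\zeta)$, since evaluation at $x$ factors through $\cB_m$. By flatness, $x$ lies on an integral curve $R\subset V(I_m)$ on which $l_1/l_0$ has degree at most $b$. By (a), $l_0$ and $l_1$ have no common zero on $R$, so $\deg R\le b$.

Lemma \ref{chow} with $j=\lfloor m_1/8\rfloor$ gives $h(R)\le81q_{m_1}/m_1^2<1/d$. By \eqref{bezout}, $R$ is contained in $X_F$.
\end{proof}

\section{Proof of Theorem \ref{height}}\label{sec:proof}

\subsection{The exceptional set}

Let $R\subset\PP^N$ be an integral curve over an algebraically closed field, with linear span of dimension $s$. Call $R$ \emph{exceptional} if $\deg R\le N/10$, or if $s\ge3$ and $\deg R<2s$.

\begin{lemma}\label{count}
Let $d\ge N+2$. For $F$ in a dense open subset of $S_d$, the exceptional curves on $X_F$ form a family of dimension at most $2N-3-d$.
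\end{lemma}

\begin{proof}
Fix $s$, the degree $s+v$, the geometric genus $g$ and the number $n$ of sections of $\cO(1)$ on the normalisation. Such a curve is determined by its span, a smooth curve with a line bundle, and $s+1$ sections. Allowing for automorphisms, this gives at most $(s+1)(N-s+n)+4g-4$ parameters. Containing $R$ imposes $H_R(d)$ linear conditions on $F$, where $H_R$ is the Hilbert function. It suffices to prove that the difference $E$ of these two numbers is at most $N-4-\kappa=2N-3-d$.

A general hyperplane section of $R$ has Hilbert function at least $\min(s+v,s+j-1)$ in degree $j\ge1$. Hence $H_R(m)\ge(s+v)m+1-v(v+1)/2$ for $m\ge v$, and $g\le v(v+1)/2$. If $\deg R\le N/10$, then together with $n\le s+v+1$ this gives
\[
E\le N-4-\kappa(s+v)-v\bigl(N-s-\tfrac52(v+1)\bigr)\le N-4-\kappa.
\]

Suppose that $s\ge3$ and $v<s$. By Clifford's theorem, which holds for line bundles on integral curves, $\cO(1)$ is nonspecial on $R$ and on its normalisation. So $p_a(R)\le v$ and $n=s+v+1-g$. By \cite{glp}, $R$ is $(v+2)$-regular, whence $H_R(d)\ge(s+v)d+1-v$. Thus
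\[
E\le N-4-\kappa(s+v)+v-v(N-s)-(s-3)g\le N-4-\kappa.\qedhere
\]
\end{proof}

Let $Z$ be the closure of the union of the exceptional curves on $X_F$. It has the dimension required in Theorem \ref{height}. If the height inequality failed for every $c$, there would be a sequence as in Section \ref{limit} with no $x$ on an exceptional curve. Exceptional curves have degree less than $2N$, so by \L o\'s's theorem it suffices to show that \emph{in the limit, $x$ lies on an exceptional curve in $X_F$}.

Inequality \eqref{R} with $s=0$ and $\s=1$ gives $\kappa\le N$. So we may assume that $d\le2N+1$. Let
\[
\Gamma=\kappa-1+Na_1
\]
be the left side of \eqref{R} for $s=1$. We distinguish two cases according to its size.

\subsection{The case $\Gamma\ge9\cdot10^4$}\label{large}

This case includes all $d\ge N+10^5$. Note that $\Gamma\le2N$, so $N\ge45000$. Take $\s=\Gamma/4N$. Then \eqref{R} with $s=1$ gives $p_d(\s)\ge\Gamma/2-1$. Let $s$ now be the number of $a_i\ge\s$. We have $1\le s\le4N/\Gamma$ and $a_1\le4\s$, so $(a_1-\s)(s+1)\le6$. If $h_s>0$, Lemma \ref{kill}(2) gives $p_d(\s)\le6/h_s+1$. In any case, therefore, $h_s\le13/\Gamma$.

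Apply \eqref{R} again, with this $s$ and with the threshold $100/d$. Its left side is $d-s-1-Nh_s$, and $r_s\le(s+1)d$. We get
\[
q_d(100/d)\le101(s+1)+Nh_s+1\le825N/\Gamma\le d/100.
\]
For the ideal $I(100/d)$ we have $H(m)\le1+md/100$. For $m\ge d/4$, (G2) gives $b(m)\le d/50$, and then (G1) gives $(I,l_0,l_1)_m=S_m$. So Proposition \ref{curve} applies with $m_1=d$. The resulting curve has degree at most $d/50\le N/10$, and is exceptional.

\subsection{The case $\Gamma<9\cdot10^4$}\label{small}

Suppose that for arbitrarily large $N$ there is a limit point $x$ with $\Gamma<9\cdot10^4$ lying on no exceptional curve. We derive a contradiction, which establishes the existence of $N_0$. Asymptotic notation now refers to $N\to\infty$.

The numbers $Na_i$ are bounded and have mean $1$. Pass to a subsequence along which their empirical distribution converges to a probability measure $\pi$. Put
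\[
\omega=\pi((0,\infty))>0,\qquad\alpha=\inf\{\beta:\pi((0,\beta))>0\}.
\]
Then $\alpha\le1/\omega$, with equality only if $\pi$ is supported on $\{0,1/\omega\}$. For fixed $\beta>\alpha$, the number $q_1(\beta/N)$ is bounded away from $0$. So Lemma \ref{kill}(2) gives
\begin{equation}\label{bounded}
p_m(\beta/N)\le\delta_m(\beta/N)=O_\beta(1)\qquad\text{for all $m$, if $\beta>\alpha$}.
\end{equation}

\begin{lemma}\label{profile}
We have $\alpha=1/\omega$. Moreover, there is $0<c_0<1$ such that for every fixed $0<\eps<1/3$ and all large $N$,
\[
\delta_d\bigl((1-\eps)\alpha/N\bigr)\ge c_0N.
\]
\end{lemma}

\begin{proof}
Suppose first that $\omega<1$, and let $s=\lfloor\omega N\rfloor$. Then $h_s\to0$, and \eqref{R} with $\s=\beta/N$ gives
\[
(1-\omega)(1-\omega\beta)N-o(N)\le2\sum(\theta_i-\beta/N)^+.
\]
By \eqref{bounded}, there is no $\beta$ with $\alpha<\beta<1/\omega$. So $\alpha=1/\omega$. Now take $\beta=(1-\eps)\alpha$. The $\theta_i\ge(1+\eps)\alpha/N$ contribute $O_\eps(1)$ to the sum, and the others satisfy $\theta_i-\beta/N\le3\eps\theta_i$. Hence $p_d(\beta/N)\ge(1-\omega)N/7$.

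Suppose next that $\omega=1$, and let $\gamma$ be the maximum of the support of $\pi$. We claim that $\gamma\le1+\alpha$. Otherwise choose $\beta,\beta'$ with $1+\alpha<1+\beta<\beta'<\gamma$. There is an $s<N$, of size proportional to $N$, with $a_s\ge\beta'/N$. Then \eqref{R} and \eqref{bounded} give $(\beta'-1)s\le\beta s+O(1)$, which is absurd.

For fixed $\beta>\gamma$, only $o(N)$ of the $a_i$ are at least $\beta/N$. So Lemma \ref{kill}(2) applies with $j=1$, and Lemma \ref{vertical} gives $\tau<\beta/N$.

If $\alpha<1$, then $\gamma<2$, and we can choose $\beta$ with $\max(\alpha,\gamma/2)<\beta<1$. Proposition \ref{tangent} gives
\[
1\le\kappa\le\beta+(r(\beta/N)+1)/N.
\]
But $r(\beta/N)=O(1)$ by Lemma \ref{vertical} and \eqref{bounded}, a contradiction. Hence $\alpha=\gamma=1$. With $\s=(1-\eps)/N$, Proposition \ref{tangent} now gives
\[
1\le1-\eps+(2\eps\,r(\s)+1)/N.
\]
By Lemma \ref{vertical}, $\delta_d(\s)\ge r(\s)\ge N/3$.
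\end{proof}

Fix a small $\eps>0$, and put
\[
\s=(1-\eps)\alpha/N,\qquad\s'=(1+\eps)\alpha/N,\qquad m_1=\lfloor c_0N/4\rfloor.
\]
We verify the hypotheses of Proposition \ref{curve} for $I=I(\s)$ and large $N$. The constants implied by $O(\eps)$ depend only on $\omega$ and $c_0$.

\emph{Hypothesis (c).} If $\cA_{2m_1}(\s)$ had a slope at least $\s'-\s$, then Lemma \ref{kill}(1) and \eqref{bounded} would give $\delta_d(\s)\le2m_1+O_\eps(1)$, contrary to Lemma \ref{profile}. Hence
\begin{equation}\label{qsmall}
q_{m_1}\le q_{2m_1}\le(1+2m_1/\s)(\s'-\s)=O(\eps)N.
\end{equation}
Since $d\le2N+1$, this gives (c) when $\eps$ is small.

\emph{Hypothesis (a).} Let $c(m)=\dim(S/(I,l_0,l_1))_m$ for general $l_0,l_1$. For $m\ge\eps N$, (G3) gives $c(m)=O_\eps(1)$. In this range $c$ is nonincreasing by Macaulay's theorem, and $(I,l_0,l_1,l_2)_m=S_m$ by (G1). Choose $m$ with $2\eps N\le m\le3\eps N$ and $c(m)=c(m+1)$. We claim that $c(m)=0$.

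Otherwise, by Gotzmann's theorem, $V(I_m)$ contains an integral surface $\Sigma$ of degree $O_\eps(1)$. Lemma \ref{chow} with $j=\lfloor\eps N/4\rfloor$ gives $h(\Sigma)\le m/j^3=O_\eps(N^{-2})$. The span $\Lambda$ of $\Sigma$ has bounded dimension, and is spanned by points of general linear sections of $\Sigma$. So $h(\Lambda)=O_\eps(N^{-2})$. Linear spaces of bounded dimension through $x$ have height $1-o(1)$, because $a_1=O(1/N)$. Hence $x\notin\Lambda$.

By Cramer's rule, there is a linear form $l$ vanishing on $\Lambda$ with $l(x)\ne0$ and $h(l)\le h(\Lambda)$. For this $l$ the right side of \eqref{sum} is $O_\eps(N^2)$. But $(I,l)_i$ vanishes on $\Sigma$ for $i\le m$, so the left side is at least $\sum_{i\le m}\binom{i+2}2\ge m^3/6$. This contradiction proves the claim, and (a) follows when $\eps$ is small.

\emph{Hypothesis (b).} By the claim, $b(m)$ is nonincreasing for $m\ge3\eps N$. So \eqref{sum} for a general constant $l$ gives
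\begin{equation}\label{bupper}
b(\lceil m_1/2\rceil)\le(1+O(\eps))\,\omega N.
\end{equation}
On the other hand, \eqref{bounded} and \eqref{qsmall} give
\[
H(2m_1)\ge\frac{p_{2m_1}(\s)-p_{2m_1}(\s')}{\s'}\ge(2-O(\eps))\,m_1\omega N,
\]
while $H(m_1)\le1+m_1/\s$. Since $b(m)\ge H(m)-H(m-1)$, we obtain
\[
b(m_1)\ge\frac{H(2m_1)-H(m_1)}{m_1}\ge(1-O(\eps))\,\omega N.
\]
Together with \eqref{bupper}, this gives (b) when $\eps$ is small.

Proposition \ref{curve} now yields a curve $R\subset X_F$ through $x$ with $h(R)<1/d$ and $\deg R\le(1+O(\eps))\,\omega N$. Let $s$ be the dimension of its span. Two general hyperplane sections of $R$ generate this span, so $h_s\le2h(R)\to0$. As $\pi$ gives mass $\omega$ to the point $1/\omega$, this forces $s\ge(\omega-o(1))N$. For small $\eps$ and large $N$ we therefore have $s\ge3$ and $\deg R<2s$. So $R$ is exceptional, and this contradiction completes the proof of Theorem \ref{height}. \qed

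\section{Proof of Theorem \ref{main}}

Let $\FF_q$ be the constant field of $K_0$. Apply Theorem \ref{height} with $\FF=\overline\FF_q$, $K=K_0\FF$ and $t\in K_0$. If $d\le2N-3$, the scheme of lines on a general hypersurface is smooth and nonempty \cite[V.4.3]{kollar}. In that case we multiply $\Delta$ by a polynomial whose nonvanishing ensures this.

We first show that $\Delta(j_kF)\ne0$ with probability tending to $1$. Choose a place $\mathfrak p\ne\infty$ at which $t$ is regular and \'etale, with residue field $\FF_{\mathfrak p}\subset\FF$. For large $n$, Riemann--Roch shows that the linear map
\[
H^0(\cO(n\infty))\to\FF_{\mathfrak p}^{\,k+1},\qquad f\mapsto\bigl(D_jf(\mathfrak p)\bigr)_{0\le j\le k},
\]
is surjective. The value of $j_kF$ at $\mathfrak p$ is then uniformly distributed, so $\Delta(j_kF)=0$ with probability at most $\deg\Delta/\#\FF_{\mathfrak p}$. The degree of $\mathfrak p$ can be arbitrarily large, which proves the assertion.

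Suppose now that $\Delta(j_kF)\ne0$, and let $L/K_0$ be finite and separable. By Theorem \ref{height} applied to $L\FF$, the points of $(X_F\setminus Z)(L)$ have bounded height. The constant field of $L$ is finite, so there are finitely many such points. This proves (1). If $d\ge2N-2$, then $Z$ is empty and $X_F(L)$ is finite. If $d\le2N-3$, the scheme of lines on $X_F$ is smooth and nonempty, so $X_F$ contains a line defined over a finite separable extension $L$, and $X_F(L)$ is infinite. This proves (2). \qed

\end{document}
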